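\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\def\er{\mathbb R}
\def\H{\mathcal H}
\def\I{\mathbb I}
\def\dist{\operatorname{dist}}
\def\osc{\operatorname{osc}}
\def\spt{\operatorname{spt}}
\def\dive{\operatorname{div}}
\def\eps{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}

\title[Lebesgue points of finite--entropy solutions]
{Lebesgue points of finite--entropy solutions and Hausdorff measure of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be the set of non--Lebesgue points of a solution with finite entropy production, either of the eikonal equation in the plane or of a conservation law with convex flux in one space variable. For gauges $h(r)=r\,\omega(r)$ with slowly varying $\omega$ we show that $\H^h(S)=0$ for all such solutions if and only if
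$$\int_0^1\sqrt{\omega(r)}\,\frac{dr}{r}<\infty .$$
In particular, $S$ need not have $\sigma$--finite length. This disproves the conjecture of De Lellis and Otto that $\H^1$ almost every point outside the jump set is a Lebesgue point. The counterexample extends to every non--affine flux in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Among the weak solutions of the eikonal equation
\begin{equation}\label{Eeik}
|m|=1,\qquad \dive m=0\qquad\text{in }\Omega\subset\er^2,
\end{equation}
and of the conservation law
\begin{equation}\label{Ecl}
\partial_tu+\partial_xf(u)=0,
\end{equation}
the \textit{finite--entropy solutions} are those whose entropy productions are Radon measures, of arbitrary sign. This class contains, for example, all limits of sequences with bounded Aviles--Giga energy. Such solutions need not be $BV$ functions, see \cite{ADM}, but they have a similar structure. By De Lellis and Otto \cite{DO} there is a rectifiable jump set $J$ of $\sigma$--finite length, and the solution has vanishing mean oscillation $\H^1$ a.e.\ outside $J$. The corresponding theorem for conservation laws in any dimension is due to De Lellis, Otto and Westdickenberg \cite{DOW}.

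Let $S$ be the set of points which are not Lebesgue points of the solution. For a $BV$ function in the plane the Federer--Vol'pert theorem gives
\begin{equation}\label{Econj}
\H^1(S\setminus J)=0 .
\end{equation}
It was conjectured in \cite[Conjecture 1]{DO} that \eqref{Econj} holds for all finite--entropy solutions of \eqref{Eeik}. For the same question on conservation laws see \cite{DOW}, \cite{LO} and \cite{Ma1}. If the entropy production has a sign, the answer is affirmative by a theorem of Silvestre \cite{Si}. Without the sign, the best results known to us state that $S$ has codimension at least one. They are due to Lamy and Otto \cite{LO} for Burgers' equation, to Marconi \cite{Ma1} for general nonlinear fluxes, and to Lamy and Marconi \cite{LM} for \eqref{Eeik}.

We show that \eqref{Econj} is false, and we determine how large $S$ can be. Let $\H^h$ be the Hausdorff measure with gauge $h(r)=r\,\omega(r)$, where $\omega$ is slowly varying in the sense of \eqref{Eomega} below. For \eqref{Eeik}, and for \eqref{Ecl} with $f''>0$, we prove that
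\begin{equation}\label{Emain}
\H^h(S)=0\text{ for all finite--entropy solutions}
\iff \int_0^1\sqrt{\omega(r)}\,\frac{dr}r<\infty,
\end{equation}
see Theorem \ref{Tmain}. Thus $S$ is always a null set for the gauge $r\log^{-\alpha}(e/r)$ if $\alpha>2$, while it can have positive measure if $\alpha=2$. The second part of the conjecture in \cite{DO} says that the entropy production is concentrated on $J$. It was proved for Burgers' equation in \cite{Ma2} and is not studied here.

The sufficiency of the integral condition in \eqref{Emain} is proved using ideas from the comparison of the $AM$--modulus with the Hausdorff measure of codimension one by Honzlov\'a Exnerov\'a, Mal\'y and Martio \cite{HMM}. In \cite[Lemmata 3.6 and 4.2]{HMM} a set is estimated by passing to level sets, stopping at balls where a level set has intermediate density, and charging disjoint balls to the perimeter through the relative isoperimetric inequality. This boxing method goes back to Gustin and Fleming, see also \cite{KKST}. In Sections 3 and 4 we carry it out in the space of positions and levels, with the kinetic measure in place of the co--area formula and with tubes along the characteristics in place of balls.

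The construction in Section 5 resembles the proof of \cite[Theorem 2.1]{HMM}, where the cost is superlinear: an average of $k$ test functions living on separated scales has $p$--energy of order $k^{1-p}$. Entropy production is superlinear in the amplitude, which allows us to move the value of a solution on a Cantor set by many small steps at a small total cost. The last section contains the consequences.

\section{Preliminaries}

Points of the open set $\Omega\subset\er^2$ are written $z=(t,x)$, and $|A|$ is the Lebesgue measure of $A$. We treat two cases together.
\begin{itemize}
\item[(CL)] $f\in C^2(\er)$, $f''>0$, and $u$ is a weak solution of \eqref{Ecl} with values in a compact interval $\I$. We set $U=u$, $a(v)=(1,f'(v))$ and $\chi(z,v)=\mathbf 1_{\{v<u(z)\}}$.
\item[(EK)] $m$ is a weak solution of \eqref{Eeik}. We write $m=e^{i(u-\pi/2)}$, where $u$ has values in $\I=\er/2\pi\mathbb Z$, and set $U=m$, $a(v)=e^{iv}$ and $\chi(z,v)=\mathbf 1_{\{m(z)\cdot e^{iv}>0\}}$.
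\end{itemize}
In both cases
\begin{equation}\label{Echi}
\chi(z,v)=1\ \text{ if }0<u(z)-v<\pi,\qquad \chi(z,v)=0\ \text{ if }0\le v-u(z)<\pi .
\end{equation}
We call $U$ a \textit{finite--entropy solution} if the kinetic equation
\begin{equation}\label{Ekin}
a(v)\cdot\nabla_z\chi=\partial_v\sigma
\end{equation}
holds in the sense of distributions with a signed Radon measure $\sigma$ in the variables $(z,v)$.

In case (CL) the equation \eqref{Ekin} holds whenever all convex entropies have productions which are Radon measures, see \cite{DOW}. Conversely, for a bounded weak solution of \eqref{Ecl} put
$$\sigma_v=\partial_t(u-v)_++\partial_x\bigl[\mathbf 1_{\{u>v\}}(f(u)-f(v))\bigr]$$
and suppose that
\begin{equation}\label{EKr}
\sup_v|\sigma_v|(A)<\infty\quad\text{for each compact }A\subset\Omega .
\end{equation}
Then \eqref{Ekin} holds with $\sigma=-\sigma_v\,dv$, and the production of any convex entropy $\eta$ is the Radon measure $\int\sigma_v\,d\eta'(v)$. Our examples satisfy \eqref{EKr}.

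In case (EK) we rely on a theorem of Ghiraldin and Lamy \cite{GL}. It says that \eqref{Ekin} is equivalent to the local finiteness of the entropy productions, and that it implies
\begin{equation}\label{EBesov}
\int_{\Omega'}|m(z+\xi)-m(z)|^3\,dz\le C(\Omega')\,|\xi|
\end{equation}
for $\Omega'\Subset\Omega$ and small $\xi$.

Let $U_B$ be the mean of $U$ over a ball $B$. We say that $U$ has \textit{vanishing mean oscillation} at $z$ if the mean of $|U-U_{B(z,r)}|$ over $B(z,r)$ tends to zero as $r\to0$. If, in addition, $U_{B(z,r)}$ converges, then $z$ is a \textit{Lebesgue point}. The remaining points form the Borel set $S$. The \textit{jump set} is
$$J=\Bigl\{z\in\Omega\colon\limsup_{r\to0}r^{-1}|\sigma|(B(z,r)\times\I)>0\Bigr\}.$$
It has $\sigma$--finite $\H^1$--measure by the density theorem \cite[Theorem 2.56]{AFP}. This is the only property of $J$ that we use, so the variants of the definition in the literature make no difference.

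A \textit{gauge} is a function $h(r)=r\,\omega(r)$, where $\omega\colon(0,1]\to(0,1]$ is continuous, non--decreasing and
\begin{equation}\label{Eomega}
\omega(r)\le C_\omega\,\omega(r^2).
\end{equation}
Write $\omega_j=\omega(2^{-j})$. Iteration of \eqref{Eomega} gives constants $C$ and $p$ such that
\begin{equation}\label{Eslow}
\omega_j\le\omega_i\le C(1+j-i)^p\,\omega_j,\qquad 0\le i\le j .
\end{equation}
The integral in \eqref{Emain} converges if and only if
\begin{equation}\label{Esum}
\sum_j\sqrt{\omega_j}<\infty .
\end{equation}
By Frostman's lemma \cite[Chapter II]{Ca}, a Borel set has positive $\H^h$--measure if and only if it contains the compact support of a non--zero measure $\mu$ with
\begin{equation}\label{EFr}
\mu(B(z,r))\le h(r)\quad\text{for all }z\text{ and all }r\le1 .
\end{equation}
If $\omega(r)\to0$ as $r\to0$, such a measure vanishes on sets of $\sigma$--finite $\H^1$--measure.

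\section{A relative isoperimetric inequality for the kinetic equation}

In this section and the next one $U$ is a finite--entropy solution in either of the cases (CL) and (EK). Constants may depend on the restriction of $a$ to $\I$.

Let $e(v)=a(v)/|a(v)|$. Fix $\delta_*\in(0,1]$ so that $e$ turns by less than $\pi/4$ on each subinterval of $\I$ of length $\delta_*$. We use the \textit{tubes}
$$T(z,v,r,\delta)=\{z+t\,e(v)+x\,e(v)^\perp\colon |t|<r/\delta,\ |x|<r\}.$$
For an interval $I\subset\I$ and $i=0,1$, let $A_i(I)$ be the set of points $\zeta\in\Omega$ such that $\chi(\zeta,\cdot)=i$ on $I$. Let $G^+(I)$ be the set of $\zeta$ for which $\chi(\zeta,\cdot)$ fails to be non--increasing on $I$, and $G^-(I)$ the set where it fails to be non--decreasing. In case (CL) the set $G^+(I)$ is empty.

The next lemma rests on the classical interaction functional. It was applied to finite--entropy solutions by Golse and Perthame \cite{GP}, and to \eqref{Eeik} in \cite{GL}. What matters here is that only the levels in $I$ appear in the conclusion.

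\begin{lemma}\label{Liso}
For each $\gamma>0$ there are $c>0$ and $L\ge1$ with the following property. Let $0<\delta\le\delta_*$, $I=(v,v+\delta)\subset\I$ and $T=T(z,v,Lr,\delta)\Subset\Omega$. If
\begin{equation}\label{Eiso1}
|A_i(I)\cap B(z,r)|\ge\gamma r^2,\qquad i=0,1,
\end{equation}
and
\begin{equation}\label{Eiso2}
\min_\pm|G^\pm(I)\cap T|\le c\,r^2/\delta,
\end{equation}
then
\begin{equation}\label{Eiso3}
|\sigma|(T\times I)\ge c\,\delta^2r .
\end{equation}
\end{lemma}

\begin{proof}
Replacing $\chi$ by $1-\chi$ if necessary, we may assume that the minimum in \eqref{Eiso2} is attained by $G^+=G^+(I)$. Use the coordinates $(s,y,w)$ of the point
$$\bigl(z+(rs/\delta)\,e(v)+ry\,e(v)^\perp,\ v+\delta w\bigr).$$
Then $T\times I=(-L,L)^2\times(0,1)$, and \eqref{Ekin} becomes
$$a_0(w)\bigl(\partial_s+b(w)\partial_y\bigr)\chi=\partial_w\tilde\sigma .$$
Here $b(0)=0$, and both $a_0$ and $b'$ lie between $1/\lambda$ and $\lambda$ for a constant $\lambda\ge1$, because $|a|$ and $\det(a,a')$ are bounded above and below on $\I$. The total variation of $\tilde\sigma$ and the area of $G^+\cap T$ in the new coordinates are
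$$\Sigma=\frac{|\sigma|(T\times I)}{\delta^2r},\qquad \Gamma=\frac{\delta\,|G^+\cap T|}{r^2}.$$
It suffices to bound $\Sigma+\Gamma$ from below.

Set $R=1+\lambda$, $L_0=3\lambda(2R+3)$ and $L=R+2+\lambda(L_0+1)$. Take non--negative functions $\varphi_0\in C_c^\infty(0,\frac13)$ and $\varphi_1\in C_c^\infty(\frac23,1)$ with integral one. Take also $g\in C_c^\infty(-R-1,R+1)$ with $0\le g\le1$ and $g=1$ on $[-R,R]$. With $\chi_1=\chi$ and $\chi_0=1-\chi$, define for $|s|<L_0+1$
$$(\rho_i,q_i)(s,y)=\int_0^1(1,b(w))\,a_0(w)\,\chi_i(s,y,w)\,\varphi_i(w)\,g(y-b(w)s)\,dw .$$
These functions are bounded and vanish for $|y|\ge L-1$. Since $g(y-b(w)s)$ is annihilated by $\partial_s+b(w)\partial_y$, the kinetic equation gives
$$\partial_s\rho_i+\partial_yq_i=\kappa_i,$$
where $\kappa_i$ is a measure of total variation at most $C\Sigma$.

Outside $G^+$, either $\chi_1=0$ for all $w>\frac23$ or $\chi_0=0$ for all $w<\frac13$. Hence $q_1\rho_0-q_0\rho_1$ vanishes there, and
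\begin{equation}\label{Eint}
\iint|q_1\rho_0-q_0\rho_1|\,dy\,ds\le C\Gamma .
\end{equation}
The ball $B(z,r)$ lies in $\{|s|<\delta,\ |y|<1\}$, where $g(y-b(w)s)=1$. By \eqref{Eiso1},
\begin{equation}\label{Emass}
\frac1{2\delta}\int_{-\delta}^{\delta}\int\rho_i\,dy\,ds\ge\frac\gamma{2\lambda}.
\end{equation}

Mollify $\rho_i$, $q_i$ and $\kappa_i$ at a small scale $\eps$, and put
$$M_i(s)=\int\rho_i^\eps(s,y)\,dy,\qquad
\Psi(s)=\iint_{y<y'}\rho_1^\eps(s,y)\,\rho_0^\eps(s,y')\,dy\,dy' .$$
The function $M_i$ is bounded by $C$ and varies by at most $C\Sigma$ on $[-L_0,L_0]$. By \eqref{Emass} it is at least $\gamma/(2\lambda)-C\Sigma-o(1)$ there, as $\eps\to0$.

We have $(b(\frac23)-b(\frac13))L_0\ge2R+3$. Thus the support of $\rho_1^\eps$ lies to the left of the support of $\rho_0^\eps$ at $s=-L_0$, and to the right of it at $s=L_0$. Consequently $\Psi(-L_0)=M_0(-L_0)M_1(-L_0)$ and $\Psi(L_0)=0$. Differentiation gives
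$$\Bigl|\Psi'(s)+\int(q_1^\eps\rho_0^\eps-q_0^\eps\rho_1^\eps)\,dy\Bigr|
\le C\int(|\kappa_0^\eps|+|\kappa_1^\eps|)\,dy .$$
We integrate over $[-L_0,L_0]$, let $\eps\to0$ and use \eqref{Eint}. The result is
$$\Bigl(\frac\gamma{2\lambda}-C\Sigma\Bigr)_+^2\le C(\Sigma+\Gamma).$$
Hence $\Sigma+\Gamma\ge2c$ for some $c>0$, and \eqref{Eiso2} implies \eqref{Eiso3}.
\end{proof}

\section{$\H^h(S)=0$}

In this section $h$ is a gauge satisfying \eqref{Esum}. The constants $c$ and $L$ are those of Lemma \ref{Liso} for $\gamma=1/4$. Given a parameter $\Lambda\ge1$, we set
$$r_j=2^{-j},\qquad \delta_j=\Lambda\sqrt{\omega_j},\qquad \ell_j=r_j/\delta_j .$$
The sequence $(\delta_j)$ is non--increasing and summable. By \eqref{Eslow},
\begin{equation}\label{Elength}
\ell_j\le C\ell_i\quad\text{for }j\ge i,
\end{equation}
with $C$ independent of $\Lambda$. Moreover $2L\ell_j\le2^{-j/2}$ for large $j$, so that $\omega(2L\ell_j)\le C_\omega\omega_j$.

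We first dispose of the hypothesis \eqref{Eiso2}.

\begin{lemma}\label{Lgood}
Let $\mu$ have compact support in $\Omega$ and satisfy \eqref{EFr}. Then $\mu$ a.e.\ point $z$ has the following properties.
\begin{enumerate}[\rm(a)]
\item $U$ has vanishing mean oscillation at $z$.
\item For all large $j$, \eqref{Eiso2} holds with $r=r_j$, $\delta=\delta_j$ and every $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (CL) the property (b) is trivial. Suppose that (a) fails at $z$. As $u$ is bounded, there are $\delta\in(0,\delta_*]$, $\gamma>0$ and arbitrarily small balls $B=B(z,r)$ in which both $\{u\le u_B\}$ and $\{u\ge u_B+\delta\}$ have measure at least $\gamma r^2$. Lemma \ref{Liso}, with this $\gamma$ and $v=u_B$, shows that $z\in J$. Since $\omega_j\to0$, we have $\mu(J)=0$.

In case (EK) let
$$O(z,r)=r^{-2}\int_{B(z,r)}|m-m_{B(z,r)}|^3 .$$
Choose an open set $\Omega'$ with $\spt\mu\subset\Omega'\Subset\Omega$. By Jensen's inequality, \eqref{EFr} and \eqref{EBesov}, for small $r$ we have
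\begin{equation}\label{EO}
\int O(z,r)\,d\mu(z)\le C\,\frac{h(r)}{r^4}\int_{|\xi|<2r}\int_{\Omega'}|m(\zeta+\xi)-m(\zeta)|^3\,d\zeta\,d\xi\le C\omega(r).
\end{equation}
The series $\sum\omega_j$ and $\sum\omega_j/\delta_j$ converge. Hence, for $\mu$ a.e.\ $z$,
$$O(z,r_j)\to0\quad\text{and}\quad O(z,2L\ell_j)/\delta_j\to0 .$$
The first limit gives (a).

If $I$ has length at most one, then $u\in I$ on $G^-(I)$ and $u-\pi\in I$ on $G^+(I)$. So $m$ maps these sets into two arcs at distance greater than one. On one of the two sets, $m$ therefore differs by at least $1/2$ from its mean over $B(z,2L\ell_j)$. This ball contains $T=T(z,v,Lr_j,\delta_j)$, and thus
$$\min_\pm|G^\pm(I)\cap T|\le C\ell_j^2\,O(z,2L\ell_j)=C\,\frac{r_j^2}{\delta_j}\,\frac{O(z,2L\ell_j)}{\delta_j}.$$
The second limit gives (b).
\end{proof}

\begin{thm}\label{Tnull}
If \eqref{Esum} holds, then $\H^h(S)=0$ for each finite--entropy solution.
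\end{thm}

\begin{proof}
Let $\mu$ be as in Lemma \ref{Lgood}. By Frostman's lemma it is enough to show that $\mu(S)=0$. Set
$$\osc(z)=\limsup_{i,j\to\infty}|U_{B(z,r_i)}-U_{B(z,r_j)}| .$$
In view of Lemma \ref{Lgood}(a), we have to prove that $\osc=0$ $\mu$ a.e.

Fix an open set $\Omega'$ with $\spt\mu\subset\Omega'\Subset\Omega$. By a \textit{box of generation} $j$ we mean a set
$$\mathcal B=T(z,v,Lr_j,\delta_j)\times(v,v+\delta_j)\subset\Omega\times\I$$
such that $z\in\spt\mu$ and $|\sigma|(\mathcal B)\ge c\,\delta_j^2r_j$. Choose $n$ so large that $\delta_n\le\delta_*$ and all the tubes above with $j\ge n$ lie in $\Omega'$. Let $W$ be the union of all boxes of generations $j\ge n$. This is an open set.

We claim that for $\mu$ a.e.\ $z$
\begin{equation}\label{Eslice}
\mathcal L^1(\{v\colon(z,v)\in W\})\ge\osc(z).
\end{equation}
Let $z\in\spt\mu$ have the properties in Lemma \ref{Lgood}, and write $B_j=B(z,r_j)$. Let $u_j$ be a median of $u$ in $B_j$. In case (EK) we have $|m_{B_j}|\to1$, and we take the median of the branch of $u$ whose range is centred at the angle corresponding to $m_{B_j}/|m_{B_j}|$.

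Since the mean oscillation vanishes, the mean of $\dist(u,u_j)$ over $B_j$ tends to zero. It follows that $\dist(u_j,u_{j+1})\to0$ and $\osc(z)\le\limsup_{i,j}\dist(u_i,u_j)$. It also follows that, for large $j$, each of the conditions
$$u\in[u_j-1,u_j],\qquad u\in[u_j,u_j+1]$$
holds on at least one third of $B_j$.

Let $I_j$ be the closed interval, in case (EK) the short one, with end points $u_j$ and $u_{j+1}$. Suppose that $j$ is large and $I=(v,v+\delta_j)\subset I_j$. By \eqref{Echi}, each of the sets $A_0(I)$ and $A_1(I)$ meets $B_j$ in measure at least $|B_{j+1}|/3\ge r_j^2/4$. Lemma \ref{Liso} shows that $T(z,v,Lr_j,\delta_j)\times I$ is a box. Thus the slice in \eqref{Eslice} contains the interior of $I_j$ whenever $j$ is large and the length of $I_j$ is at least $\delta_j$.

For each $k$ the set $\bigcup_{j\ge k}I_j$ is connected and has length at least $\osc(z)$. The intervals shorter than $\delta_j$ contribute at most $\sum_{j\ge k}\delta_j$ to this length. Letting $k\to\infty$ we get \eqref{Eslice}.

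Next we cover $W$. For $j=n,n+1,\dots$ select a maximal disjoint family of boxes of generation $j$ which do not meet the boxes selected earlier. Each of these families is finite, because $|\sigma|(\Omega'\times\I)<\infty$. Any box of generation $j\ge n$ meets a selected box
$$\mathcal B=T(z,v,Lr_i,\delta_i)\times(v,v+\delta_i)$$
of a generation $i\le j$. The directions of the two tubes then differ by at most $C\delta_i$. By \eqref{Elength} and $r_j\le r_i$, the given box is contained in
$$\mathcal B^*=T(z,v,Cr_i,\delta_i)\times(v-\delta_i,v+2\delta_i).$$
The tube of $\mathcal B^*$ is covered by $C/\delta_i$ balls of radius $r_i$. Hence
$$(\mu\times\mathcal L^1)(\mathcal B^*)\le Cr_i\,\omega_i=C\Lambda^{-2}\delta_i^2r_i\le C\Lambda^{-2}|\sigma|(\mathcal B).$$
We sum over the selected boxes, which are disjoint, and use \eqref{Eslice} to obtain
$$\int\osc\,d\mu\le(\mu\times\mathcal L^1)(W)\le C\Lambda^{-2}\,|\sigma|(\Omega'\times\I).$$
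Here $C$ does not depend on $\Lambda$, and the theorem follows as $\Lambda\to\infty$.
\end{proof}

\begin{rmrk}
The Besov estimate \eqref{EO} and H\"older's inequality alone would give the conclusion under the stronger assumption $\sum\omega_j^{1/3}<\infty$. The gain comes from the disjointness of the boxes: steps across different levels are charged to different parts of $\sigma$.
\end{rmrk}

\section{Solutions with many non--Lebesgue points}

Until Theorem \ref{Texample} the flux satisfies
\begin{equation}\label{Enorm}
f\in C^2(\er),\qquad f'(0)=0,\qquad 1\le f''\le2 .
\end{equation}
We construct $u$ as a limit of derivatives $\phi_x$ of continuous piecewise affine functions with
\begin{equation}\label{EHJ}
\phi_t+f(\phi_x)=0\quad\text{a.e.}
\end{equation}
Each such derivative is a weak solution of \eqref{Ecl}.

Consider in the $(s,y)$--plane the sets
$$D=\{\Delta>0\},\qquad Z=[-\tfrac1{10},\tfrac1{10}]^2,\qquad\text{where }\Delta(s,y)=1-\max(|y|,|2y-s|).$$
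Then $Z\subset D\subset(-3,3)\times(-1,1)$. A \textit{cell} with data $(v,\delta,\tau)$ is the image of the parallelogram $D$ under a map
\begin{equation}\label{Ecell}
t=t_0+\tau s,\qquad x=x_0+f'(v)\,\tau s+\delta\tau y .
\end{equation}
Its \textit{core} is the time interval $|t-t_0|\le\tau/20$. An affine function $\ell$ is \textit{adapted} to the cell if $\ell_x=v$ and $\ell_t+f(v)=-\delta^2$. If $\ell$ is adapted and $\phi=\ell+\delta^2\tau\,\psi(s,y)$, then
\begin{equation}\label{Escale}
\phi_x=v+\delta\psi_y,\qquad \phi_t+f(\phi_x)=\delta^2\bigl(\psi_s+F(\psi_y)-1\bigr),
\end{equation}
where
$$F(\xi)=\delta^{-2}\bigl(f(v+\delta\xi)-f(v)-\delta f'(v)\xi\bigr),\qquad \xi^2/2\le F(\xi)\le\xi^2 .$$
A line in the $(s,y)$--plane is called \textit{admissible} if it has the form $y=ps+q$ with $|p|\le10$.

The first lemma is the usual pyramid construction for differential inclusions, see \cite{DM}.

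\begin{lemma}\label{Lfill}
Let $P$ be a bounded convex polygon with $k$ sides, all lying on admissible lines. Let $\psi^0$ be affine with $|\psi^0_s|\le1$, $|\psi^0_y|\le1$ and $\psi^0_s+F(\psi^0_y)<1$. Then there is a minimum $\psi$ of $k$ affine functions such that $\psi=\psi^0$ on $\partial P$ and
$$\psi_s+F(\psi_y)=1,\qquad|\psi_y|\le31\qquad\text{a.e.\ in }P .$$
\end{lemma}

\begin{proof}
Write $P=\bigcap_i\{l_i>0\}$ with $l_i=\pm(y-p_is-q_i)$. For the affine function $\psi^0+\alpha l_i$ the expression $\psi_s+F(\psi_y)-1$ is negative at $\alpha=0$. At $\alpha=30$ it is at least $29^2/2-302>0$. So it vanishes for some $\alpha_i\in(0,30)$. Take $\psi=\psi^0+\min_i\alpha_il_i$.
\end{proof}

Set $K=10^4$. The next lemma performs one step of the construction.

\begin{lemma}\label{Lstep}
Let $Q$ be a cell with data $(v,\delta,\tau)$, where $|v|\le1/2$ and $\delta\le1$, and let $\ell$ be adapted to $Q$. Let $v'=v\pm\delta/8$, $\delta/4\le\delta'\le\delta$ and $\kappa\in\{1,2\}$. Then there are $\kappa K$ cells with data $(v',\delta',\tau/K)$, the children of $Q$, and a continuous piecewise affine function $\phi$ on $\overline Q$ with the following properties.
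\begin{enumerate}[\rm(a)]
\item The closures of the children lie in the image of $Z$ under \eqref{Ecell}, and their mutual distances are at least $\delta\tau/(2K)$.
\item If the core of $Q$ is divided into $K$ equal intervals, then each of them is the core of exactly $\kappa$ children.
\item $\phi=\ell$ on $\partial Q$, and on each child $\phi$ is affine and adapted to it.
\item Outside the children $\phi$ satisfies \eqref{EHJ} and $|\phi_x-v|\le31\delta$. Its gradient is locally constant off $C$ lines, where $C$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the coordinates \eqref{Ecell} of $Q$. Put
$$\eta=\frac{v'-v}\delta=\pm\frac18,\qquad \vartheta=\frac{\delta'}\delta,\qquad p_0=\frac{f'(v')-f'(v)}\delta .$$
Then $|p_0|\le1/4$. A cell with data $(v',\delta',\tau/K)$ and centre $(s_c,y_c)$ consists of the points
$$(s_c,y_c)+K^{-1}(s',\,p_0s'+\vartheta y'),\qquad(s',y')\in D .$$
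Its sides lie on admissible lines, and it is contained in $\{|s-s_c|\le3/K,\ |y-y_c|\le2/K\}$. We choose the centres
$$s_c=\frac{2i+1-K}{20K},\qquad y_c=\frac{5(2\bar\imath+k)}K,\qquad 0\le i<K,\quad 0\le k<\kappa,$$
where $\bar\imath\in\{0,\dots,69\}$ is the residue of $i$ modulo $70$. Then (b) holds and the children lie in $Z$.

Two distinct centres differ by at least $5/K$ in $y$ or by at least $7/K$ in $s$. So the children are $1/K$ apart in one of these coordinates. Since $|f'(v)|\le1$ and $\delta\le1$, both $s$ and $y$ are Lipschitz functions of $(t,x)$ with constant $2/(\delta\tau)$. This proves (a).

Let $\beta=1-F(\eta)-\vartheta^2$, so that $|\beta|\le1$. Define on $\overline D$
$$\psi^0=\max\bigl(-\Delta/4,\ \min(\Delta/4,\ \beta s+\eta y)\bigr).$$
This function vanishes on $\partial D$. On $Z$ we have $\Delta/4\ge7/40$ and $|\beta s+\eta y|\le9/80$, hence $\psi^0=\beta s+\eta y$ there. Where $\psi^0=\beta s+\eta y$, we have $\psi^0_s+F(\psi^0_y)=1-\vartheta^2$. Where $\psi^0=\pm\Delta/4$, we have $|\psi^0_s|\le1/4$ and $|\psi^0_y|\le1/2$, so that $\psi^0_s+F(\psi^0_y)\le1/2$.

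The function $\psi^0$ is locally affine off the lines $y=s$, $y=s/3$ and
$$\beta s+\eta y=\pm\tfrac14(1-l),\qquad l\in\{\pm y,\ \pm(2y-s)\}.$$
In the last equations the coefficient of $y$ has modulus at least $1/8$, and that of $s$ at most $5/4$. Thus all these lines are admissible, and so are the sides of $D$.

Cut $D$ along these lines and along the lines containing the sides of the children. We get a bounded number of convex polygons. On each of them $\psi^0$ is affine, and each of them either lies in a child or misses all children. On the polygons of the second kind replace $\psi^0$ by the function of Lemma \ref{Lfill}, and call the result $\psi$. By \eqref{Escale}, the function $\phi=\ell+\delta^2\tau\psi$ satisfies (c) and (d).
\end{proof}

\begin{thm}\label{Texample}
Let $f$ be of class $C^2$ near a point $v_*$ with $f''(v_*)\ne0$, and let $h$ be a gauge with $\sum\sqrt{\omega_j}=\infty$. Then there is a weak solution $u$ of \eqref{Ecl} in $\er^2$, with values in a prescribed neighbourhood of $v_*$, such that \eqref{EKr} holds and $\H^h(S)>0$.
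\end{thm}

\begin{proof}
After a translation of $u$ and a linear change of $(t,x)$, we may assume that $v_*=0$, $f'(0)=0$ and $f''(0)=3/2$. These changes affect neither \eqref{EKr} nor the positivity of $\H^h(S)$. Fix a small $\eps\in(0,1/4)$. Our solution will have values in $[-40\eps,40\eps]$, so we can modify $f$ outside this interval and assume \eqref{Enorm}.

\smallskip
\textit{The parameters.} Let $N_0=1$. Put $N_{j+1}=2N_j$ if $N_j\omega_{j+1}<1$, and $N_{j+1}=N_j$ otherwise. Then
\begin{equation}\label{EN}
C^{-1}\le N_j\omega_j\le2 .
\end{equation}
The upper bound follows by induction. For the lower bound, let $i\le j$ be the largest index such that $i=0$ or $N_i=N_{i-1}$. Then $N_i\omega_i\ge\omega_0$ and $N_j=2^{j-i}N_i$, and \eqref{Eslow} applies.

Starting from $v_0=0$ and $k_0=0$, define
$$\delta_j=\eps\,2^{-k_j}N_j^{-1/2},\qquad v_{j+1}=v_j+(-1)^{k_j}\delta_j/8 .$$
Here $k_{j+1}=k_j+1$ if $(-1)^{k_j}v_{j+1}\ge\eps$, and $k_{j+1}=k_j$ otherwise. Call the set of indices $j$ with $k_j=k$ the $k$-th \textit{run}. By \eqref{EN} we have $\sum N_j^{-1/2}=\infty$, so each run is finite. Therefore
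\begin{equation}\label{Ev}
|v_j|\le2\eps,\qquad\liminf_jv_j\le-\eps,\qquad\limsup_jv_j\ge\eps,\qquad\delta_j\to0 .
\end{equation}
Also $\delta_j/4\le\delta_{j+1}\le\delta_j$. Set $\tau_j=K^{-j}$ and $w_j=\delta_j\tau_j$.

\smallskip
\textit{The solution.} Tile the plane by translates of a cell $Q_0$ with data $(v_0,\delta_0,\tau_0)$, and take an affine function adapted to them. These are the cells of generation $0$. Apply Lemma \ref{Lstep} successively to the cells of generation $j=0,1,\dots$, with $v'=v_{j+1}$, $\delta'=\delta_{j+1}$ and $\kappa=N_{j+1}/N_j$. The tile $Q_0$ then contains $K^jN_j$ cells of generation $j$, all with data $(v_j,\delta_j,\tau_j)$.

Let $\phi_n$ be obtained by stopping at generation $n$ and applying Lemma \ref{Lfill}, with $P=D$ and $\psi^0=0$, in each cell of that generation. Then $\phi_n$ solves \eqref{EHJ}, and $u_n=\partial_x\phi_n$ is a piecewise constant weak solution of \eqref{Ecl} with $|u_n|\le40\eps$.

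For $n'\ge n$ we have $u_{n'}=u_n$ outside the cells of generation $n$. These cells occupy an area at most $C(2/K)^n$ in each tile. Hence $u_n$ converges in $L^1_{\rm loc}$ to a weak solution $u$, and
\begin{equation}\label{Evalue}
|u-v_j|\le31\delta_j\quad\text{in a cell of generation $j$ outside its children.}
\end{equation}

\smallskip
\textit{The entropy production.} Let $\sigma_v^n$ be the distribution $\sigma_v$ associated with $u_n$. It is a measure carried by the jump segments of $u_n$. Consider a segment with one--sided values $u^-$ and $u^+$. By the Rankine--Hugoniot condition, the density of $|\sigma_v^n|$ on it with respect to $dt$ is zero unless $v$ lies between $u^-$ and $u^+$. In that case it is the distance from $f(v)$ to the chord of $f$ over these values, and so it is at most $|u^+-u^-|^2$.

Assign a jump point to the last generation $j\le n$ in which it belongs to a closed cell. In each cell of generation $j$ the assigned points lie on at most $C$ segments, each of duration at most $6\tau_j$. On them $|u^\pm-v_j|\le C_1\delta_j$ with an absolute constant $C_1$. This includes the boundary of the cell, since its outer side belongs to the part of the parent outside the children or, if $j=0$, to a neighbouring tile. Consequently
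\begin{equation}\label{Ecost}
|\sigma^n_v|(\overline{Q_0})\le C\sum_{j\in\mathcal J(v)}N_j\delta_j^2=C\eps^2\sum_{j\in\mathcal J(v)}4^{-k_j},
\end{equation}
where $\mathcal J(v)=\{j\colon|v-v_j|\le C_1\delta_j\}$.

Let $i<j$ be elements of $\mathcal J(v)$ in the same run. The sequence $(v_l)$ is monotone along the run, so
$$\sum_{l=i}^{j-1}\delta_l=8|v_j-v_i|\le16C_1\delta_i .$$
By \eqref{EN} and \eqref{Eomega}, the terms with $l\le2i$ are at least $\delta_i/C$. Thus $\min(i,j-i)\le C$. It follows that each run contains a bounded number of elements of $\mathcal J(v)$, and \eqref{Ecost} is bounded uniformly in $v$ and $n$. The same bound holds in every tile. Letting $n\to\infty$ we obtain \eqref{EKr}.

\smallskip
\textit{Non--Lebesgue points.} Let $E$ be the compact set of those points of $Q_0$ which lie in a cell of every generation. Let $z\in E$, and let $(s_0,y_0)\in Z$ be its coordinates in the cell of generation $j$ which contains it. The rectangle
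$$\{|s-s_0|\le\delta_j/10,\ \tfrac15\le y\le\tfrac3{10}\}$$
lies in $D\setminus Z$. Its image under \eqref{Ecell} has area $w_j^2/50$ and is contained in $B(z,w_j)$. By \eqref{Evalue}, $|u-v_j|\le31\delta_j$ on this image. If $z$ were a Lebesgue point, the sequence $(v_j)$ would converge, contrary to \eqref{Ev}. Hence $E\subset S$.

\smallskip
\textit{The size of $E$.} Let $\mu$ be the probability measure on $E$ which gives the mass $(K^jN_j)^{-1}$ to each cell $Q\subset Q_0$ of generation $j$. By Lemma \ref{Lstep}(b), applied to all descendants of $Q$, the projection of $\mu|_Q$ to the time axis is uniformly distributed on the core of $Q$. Its density is $10/N_j$.

Given a small $r>0$, choose $j\ge1$ with
$$w_j/(4K)\le r<w_{j-1}/(4K).$$
By Lemma \ref{Lstep}(a), distinct cells of generation $j$ in $Q_0$ are at least $w_{j-1}/(2K)$ apart. A ball of radius $r$ thus meets at most one of them, and \eqref{EN} gives
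$$\mu(B(z,r))\le20r/N_j\le Cr\,\omega_j .$$
Since $w_j\ge\eps(4K)^{-j}$, we have $r\ge2^{-Cj}$, and \eqref{Eomega} yields $\omega_j\le C\omega(r)$. So a positive multiple of $\mu$ satisfies \eqref{EFr}, and $\H^h(E)>0$.
\end{proof}

\begin{cor}\label{Ceik}
If $\sum\sqrt{\omega_j}=\infty$, then \eqref{Eeik} has a finite--entropy solution in $\er^2$ with $\H^h(S)>0$.
\end{cor}

\begin{proof}
Apply Theorem \ref{Texample} with $f(v)=-\sqrt{1-v^2}$ and $v_*=0$, and put $m=(u,f(u))$. Then $m$ solves \eqref{Eeik} and has the same Lebesgue points as $u$. For $|v|<\pi/2$ we have
$$\mathbf 1_{\{m\cdot e^{iv}>0\}}=\mathbf 1_{\{u>\sin v\}},\qquad e^{iv}=\cos v\,\bigl(1,f'(\sin v)\bigr).$$
Hence $e^{iv}\cdot\nabla_z\mathbf 1_{\{m\cdot e^{iv}>0\}}=-\partial_v(\sigma_{\sin v})$ for these $v$. The left side is $\pi$--periodic in $v$, and both it and $\sigma_{\sin v}$ vanish near $v=\pm\pi/2$. So \eqref{Ekin} holds with the $\pi$--periodic extension of $-\sigma_{\sin v}\,dv$.
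\end{proof}

\section{The size of the set of non--Lebesgue points}

Theorems \ref{Tnull} and \ref{Texample} and Corollary \ref{Ceik} together prove \eqref{Emain}.

\begin{thm}\label{Tmain}
Consider either the eikonal equation \eqref{Eeik}, or the conservation law \eqref{Ecl} with a given flux $f\in C^2(\er)$, $f''>0$. Let $h(r)=r\,\omega(r)$ be a gauge. Then $\H^h(S)=0$ for every finite--entropy solution if and only if
$$\int_0^1\sqrt{\omega(r)}\,\frac{dr}r<\infty .$$
\end{thm}

The gauge $h(r)=r\log^{-2}(e/r)$ gives the answer to the conjecture, in any dimension.

\begin{cor}\label{Cconj}
\begin{enumerate}[\rm(a)]
\item There is a finite--entropy solution of \eqref{Eeik} for which $S$ does not have $\sigma$--finite $\H^1$--measure. In particular, $\H^1(S\setminus J)=\infty$.
\item Let $d\ge1$ and let $\mathbf f\in C^2(\er;\er^d)$ be non--affine. Then the equation
$$\partial_tu+\dive_x\mathbf f(u)=0$$
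has a bounded weak solution in $\er^{1+d}$ such that the production of every convex entropy is a Radon measure, while the set of non--Lebesgue points does not have $\sigma$--finite $\H^d$--measure.
\end{enumerate}
\end{cor}

\begin{proof}
For this gauge the integral diverges and $\omega(r)\to0$. Part (a) follows from Corollary \ref{Ceik}, because sets of $\sigma$--finite length, $J$ among them, are $\H^h$--null.

In (b) we may assume that the first component $f$ of $\mathbf f$ is not affine. Let $u(t,x_1)$ be the solution of Theorem \ref{Texample}, regarded as a function on $\er^{1+d}$. It solves the equation, and its entropy productions are the products of the planar ones with $\mathcal L^{d-1}$. No point of $S\times\er^{d-1}$ is a Lebesgue point.

Let $\mu$ be a non--zero measure on $S$ satisfying \eqref{EFr}. The measure $\mu\times\mathcal L^{d-1}$ gives mass at most $Cr^d\omega(r)$ to balls of radius $r\le1$. Hence it vanishes on sets of $\sigma$--finite $\H^d$--measure, but it does not vanish on $S\times\er^{d-1}$.
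\end{proof}

\begin{rmrk}
The conjecture fails also for limits of sequences with bounded Aviles--Giga energy
$$\int_B\eps|\nabla^2\phi_\eps|^2+\eps^{-1}(1-|\nabla\phi_\eps|^2)^2,$$
where $B$ is a disc. By \cite{CD} and \cite{Po}, each $BV$ solution of \eqref{Eeik} in $B$ is an $L^1$--limit of rotated gradients $\nabla^\perp\phi_\eps$ whose energies are asymptotically at most $C\int_J|m^+-m^-|^3\,d\H^1$. The solution in Corollary \ref{Ceik} is the limit of the piecewise constant solutions $m_n=(u_n,f(u_n))$. For these the jump integral over $B$ is at most
$$C\sum_jN_j\delta_j^3\le C\sum_j4^{-k_j}\delta_j<\infty,$$
since the sum of the $\delta_j$ over a run is bounded. A diagonal argument, in a disc containing $E$, proves the assertion.
\end{rmrk}

\begin{examples}
For $h(r)=r\log^{-\alpha}(e/r)$, $\alpha\ge0$, every finite--entropy solution has $\H^h(S)=0$ exactly when $\alpha>2$. On the next scale, let
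$$h(r)=r\,\log^{-2}(e/r)\,\bigl(\log\log(e^e/r)\bigr)^{-\alpha},\qquad\alpha\ge0 .$$
The threshold is again $\alpha>2$. Since $r^{1+\eps}\le C r\log^{-3}(e/r)$ for $r\le1$, Theorem \ref{Tnull} contains the bound $\dim S\le1$ of \cite{LO} and \cite{LM}.
\end{examples}

\end{document}
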